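\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{On global stability of a uniform magnetic field\\ in an inviscid resistive fluid}
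\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider three-dimensional incompressible magnetohydrodynamics with resistivity and without viscosity, in a bounded uniformly convex container whose wall is a perfect conductor. We prove that every nonzero uniform magnetic field is asymptotically stable. Small smooth perturbations generate global smooth solutions, which decay faster than any power of time in all Sobolev norms. No symmetry or Diophantine condition is imposed. For the inductionless model of liquid metals, every smooth initial velocity generates a global solution once the applied field is strong enough.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\Rr^3$ be a bounded domain with smooth boundary and outward unit normal $n$. An incompressible conducting fluid without viscosity obeys
\begin{equation}\label{MHD}
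\begin{gathered}
\p_tu+u\cdot\na u+\na p=j\times B,\qquad \p_tB+\curl E=0,\\
j=\curl B,\qquad E=j-u\times B,\qquad \dive u=\dive B=0,
\end{gathered}
\end{equation}
where the resistivity has been scaled to $1$. On an impermeable, perfectly conducting wall,
\begin{equation}\label{BC}
u\cdot n=0,\qquad E\times n=0\qquad\text{on }\p\Omega.
\end{equation}
The second condition freezes $B\cdot n$. We take it equal to $B_*\cdot n$, where $B_*=\beta e_3$ with $\beta\neq0$, and we write $b=B-B_*$.

Let $W$ be the space of divergence-free fields in $L^2$, and let $V\subset W$ consist of those tangent to the boundary. The orthogonal projector onto $V$ is the Leray projector $\PP$. The orthogonal projector onto $W$ is $\QQ f=f-\na\phi$, where $\Delta\phi=\dive f$ and $\phi=0$ on the boundary. In liquid metals the induced field $b$ is usually neglected, and \eqref{MHD}--\eqref{BC} is replaced by the inductionless model
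\begin{equation}\label{IL}
\p_tu+u\cdot\na u+\na p=j\times B_*,\qquad j=\QQ(u\times B_*),\qquad u(t)\in V.
\end{equation}

When $B=0$ these are the Euler equations, whose smooth solutions can break down in the presence of a wall \cite{CH}. The balance law
\[
\frac12\frac{d}{dt}\int_\Omega\big(|u|^2+|b|^2\big)dx=-\int_\Omega|j|^2dx
\]
shows that only the current is dissipated. However, motion across the lines of $B_*$ induces a current, so the field acts as a brake. This Joule damping is classical in physics \cite{Mof,Dav}. It is very degenerate: in the whole space it does not act on flows that are constant along the field.

The known stability theorems avoid this degeneracy through a special geometry. For ideal MHD in the whole space, Alfv\'en waves separate \cite{BSS}. For \eqref{MHD} on $\mathbb T^2$, stability holds under parity conditions \cite{ZZ}. On $\mathbb T^3$ it holds when $B_*$ satisfies a Diophantine condition \cite{CZZ,XJL}. The result closest to ours is due to Wang and Xin \cite{WX}, who treat a horizontally periodic layer with a free interface, crossed transversally by the field. The same kind of degenerate damping occurs for stratified flow in porous media, where the results \cite{Elg,CCL,Park} concern domains with flat boundary or none. In a bounded container there is no dispersion and no Fourier decomposition, and the field is necessarily tangent to the wall somewhere. We are not aware of any stability theorem for \eqref{MHD} in a bounded domain of $\Rr^3$. This leads to the question:
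\[
\text{\it Does a uniform magnetic field stabilize an inviscid fluid in a closed container?}
\]
We answer it for \emph{uniformly convex} domains, that is, convex domains whose boundary has positive principal curvatures.

Smooth data $(u_0,B_0)$ are called \emph{compatible} if $u_0$ and $B_0-B_*$ belong to $V$ and the derivatives $\p_t^kE|_{t=0}$, computed from \eqref{MHD}, have zero tangential trace for all $k\ge0$. This is necessary for the existence of a smooth solution.

\begin{theo}\label{theo:main}
Let $\Omega\subset\Rr^3$ be a smooth, bounded, uniformly convex domain and let $\beta\ne0$. There exist $\eps,C>0$, depending only on $\Omega$ and $\beta$, with the following property. If $(u_0,B_0)$ is compatible and
\[
\eps_0:=\|u_0\|_{H^{30}(\Omega)}+\|B_0-B_*\|_{H^{30}(\Omega)}\le\eps,
\]
then \eqref{MHD}--\eqref{BC} has a unique smooth solution on $\overline\Omega\times[0,\infty)$, and
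\begin{equation}\label{decay}
\|u(t)\|_{H^k(\Omega)}+\|B(t)-B_*\|_{H^k(\Omega)}\le C\eps_0(1+t)^{k-14},\qquad 0\le k\le14.
\end{equation}
Moreover, for all $k$ and $\nu$, the left-hand side of \eqref{decay} is $O(t^{-\nu})$ as $t\to\infty$.
\end{theo}

\begin{rema}
Small compatible data are plentiful. For instance, apply to the rest state a small smooth body force supported in $0<t<1$, and take the state reached at $t=1$.
\end{rema}

The inductionless model needs no compatibility condition, and its scaling gives a theorem for large data.

\begin{theo}\label{theo:IL}
Let $\Omega$ be as above. There exist $\eps,C>0$, depending only on $\Omega$, such that for every smooth $u_0\in V$ and every $\beta\neq0$ with $\|u_0\|_{H^{30}(\Omega)}\le\eps\beta^2$, problem \eqref{IL} has a unique global smooth solution. It satisfies
\[
\|u(t)\|_{H^k(\Omega)}\le C\|u_0\|_{H^{30}(\Omega)}(1+\beta^2t)^{k-14},\qquad0\le k\le14,
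\]
and all its Sobolev norms decay faster than any power of $t$.
\end{theo}

\begin{rema}
The number of derivatives has not been optimized. We make no claim about the whole space or about insulating walls. In both cases there are flows that induce no current.
\end{rema}

A related damping mechanism appears in the work of H.~Q.~Nguyen and T.~T.~Nguyen \cite{NN} on optimal rearrangement maps. They study a transport equation with no apparent dissipation, and find that the velocity solves an equation containing the damping term $\PP(Mu)$, with $M$ a positive matrix supplied by the steady state. Since derivatives do not commute with $\PP$, they recover this damping in high norms by means of derivatives adapted to the boundary and a triangular hierarchy of estimates.

The same structure is present here. If $b=\curl A$ with $A\in W$ and $A\times n=0$, then Ohm's law reads $j=\QQ(u\times B)-\p_tA$. Hence
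\begin{equation}\label{eq:intro}
\p_tu+\PP(u\cdot\na u)+\PP\big(B_*\times\QQ(u\times B_*)\big)=\PP(B_*\times\p_tA)+\text{quadratic terms}.
\end{equation}
The third term is a nonnegative operator applied to $u$. Two new difficulties arise:
\begin{itemize}
\item[(i)] This operator has no spectral gap. Commutators of lower order, which are absorbed by the gap in \cite{NN}, are now as large as the damping. The situation is worst along the curve where $B_*$ is tangent to the wall.
\item[(ii)] The potential $A$ solves a parabolic problem, whose boundary condition is destroyed by the derivatives that suit $u$.
\end{itemize}

For (i), we map $\Omega$ to the ball so that the coupling $u\times B_*$ has constant coefficients. We then use powers of the Legendre operator of the ball as our boundary adapted derivatives. This operator commutes exactly with the Leray projector, as observed by Colin de Verdi\`ere and Vidal \cite{CdVV} in the spectral theory of rotating ellipsoids (see also \cite{BR}). It commutes with $\QQ$ as well. In the resulting scale of norms, the current controls the velocity with the loss of a single derivative. In ordinary norms this gives the following inequality, which may be useful elsewhere.

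\begin{theo}\label{theo:coer}
Let $\Omega$ be as above. For every smooth $u\in V$,
\[
\|u\|_{L^2(\Omega)}\le C\|\QQ(u\times e_3)\|_{H^1(\Omega)}.
\]
\end{theo}

For (ii), we order the estimates by the number of time derivatives, in place of the number of normal derivatives used in \cite{NN}. Time derivatives are also traded for elliptic regularity in \cite{WX}. The remaining commutators let the top norm grow linearly in time. We compensate for this by the fast decay of low norms, in the spirit of the two-tier arguments of \cite{GT,Elg}.

We shall also need the following local theory.

\begin{theo}\label{theo:lwp}
For compatible data, \eqref{MHD}--\eqref{BC} has a unique maximal smooth solution on $\overline\Omega\times[0,T^*)$. If $T^*<\infty$, its $H^{10}(\Omega)$ norm is unbounded. The same holds for \eqref{IL} with smooth $u_0\in V$.
\end{theo}

Section \ref{sec:comm} contains the commutator estimates and the proof of Theorem \ref{theo:coer}. We prove Theorem \ref{theo:IL} in Section \ref{sec:IL}, and Theorems \ref{theo:lwp} and \ref{theo:main} in Section \ref{sec:MHD}. We write $\ip{t}=1+t$, and $x\les y$ for $x\le Cy$, where $C$ may depend on $\Omega$, $\beta$ and the indices of the norms.

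\section{Commutator estimates}\label{sec:comm}

\subsection{A boundary adapted system of derivatives}

Let $\Bb$ be the closed unit ball, with points $X=(X',X_3)$.

\begin{lemm}\label{lemm:Phi}
There is an orientation preserving smooth diffeomorphism $\Phi:\Bb\to\overline\Omega$ such that $\p_3\Phi=\lambda e_3$ for a constant $\lambda>0$.
\end{lemm}
\begin{proof}
Let $D$ be the horizontal projection of $\overline\Omega$. Denote by $c(x')$ the height of the midpoint of the vertical chord over $x'\in D$, and by $q(x')$ the square of its half-length. Both are smooth in the interior of $D$.

At a boundary point where $e_3$ is tangent, a defining function $\varrho$ of $\Omega$ satisfies $\p_3\varrho=0$ and $\p_3^2\varrho>0$. By the Malgrange preparation theorem, $\varrho$ is locally a positive smooth multiple of $(x_3-c(x'))^2-q(x')$, with $c$ and $q$ smooth. Since $\na\varrho\ne0$, we have $\na q\neq0$ there. Thus $D$ is smooth, $c$ and $q$ are smooth up to $\p D$, and $q=0$, $\na q\ne0$ on $\p D$.

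In the interior, $\sqrt q$ has negative definite Hessian. So $q$ has exactly one critical point, a nondegenerate maximum, whose value we call $\lambda^2$. Take a Morse chart at this point. Extend it along the flow of a vector field $\xi$ that satisfies $\xi\cdot\na q=-1$ away from the maximum and is radial in the chart. This gives a diffeomorphism $\chi$ of the closed unit disc onto $D$ with $q(\chi(X'))=\lambda^2(1-|X'|^2)$. After a reflection we may assume that $\chi$ preserves orientation. Set $\Phi(X)=\big(\chi(X'),\,c(\chi(X'))+\lambda X_3\big)$.
\end{proof}

Put $\rho=\det\na\Phi$ and $a=\rho^{-1}(\na\Phi)^T\na\Phi$, a smooth positive definite symmetric matrix. For a vector field $w$ on $\Omega$, let
\[
\hat w=\rho(\na\Phi)^{-1}w\circ\Phi,\qquad w^\flat=(\na\Phi)^Tw\circ\Phi=a\hat w.
\]
The map $w\mapsto\hat w$ preserves the conditions $\dive w=0$ and $w\cdot n=0$. The map $w\mapsto w^\flat$ preserves gradients and the condition $w\times n=0$. Furthermore,
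\[
\widehat{\curl w}=\curl w^\flat,\qquad (w_1\times w_2)^\flat=\rho^{-1}\hat w_1\times\hat w_2,\qquad \hat e_3=\lambda^{-1}\rho\, e_3.
\]

From now on, except in Section \ref{sec:lwp}, the symbols $V,W,\PP,\QQ$ refer to the ball, and $\|\cdot\|$, $\ip{\cdot,\cdot}$ are the norm and scalar product of $L^2(\Bb)$. We recall the div--curl theory in this domain \cite{ABDG}. For $G\in V$ there is a unique $SG\in W\cap H^1$ with curl $G$ and zero tangential trace. For $J\in W$ there is a unique $S^*J\in V\cap H^1$ with curl $J$. Both operators are bounded from $L^2$ to $H^1$, and an integration by parts shows that they are adjoint. By uniqueness, $\QQ F=S\curl F$ whenever $F\times n=0$, and $\PP F=S^*\curl F$.

Set $U=\hat u$, $G=\hat b$, $J=\hat\jmath$, $v=\rho^{-1}U$ and $\gamma=\beta/\lambda$. Define
\[
\cC U=\gamma\QQ(U\times e_3),\qquad \cC^*J=\gamma\PP(e_3\times J),\qquad \cM U=\PP(aU)\qquad(U\in V,\ J\in W).
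\]
We have $(u\cdot\na u)^\flat=a\,v\cdot\na U+\Gamma(U,U)$, where $\Gamma$ is a bilinear expression with smooth coefficients and no derivatives. Also $E^\flat=aJ-\gamma U\times e_3-\rho^{-1}U\times G$. Therefore \eqref{MHD}--\eqref{BC} gives
\begin{align}
\cM\p_tU+\cC^*J&=\PP\big(-a\,v\cdot\na U-\Gamma(U,U)+\rho^{-1}J\times G\big),\label{eq:U}\\
\QQ(aJ)+S\p_tG&=\cC U+\QQ(\rho^{-1}U\times G),\label{eq:Ohm}\\
J&=\curl(aG).\label{eq:Amp}
\end{align}
The model \eqref{IL} becomes \eqref{eq:U}--\eqref{eq:Ohm} with $G=0$ and $J\in W$.

We now introduce the Legendre operator
\begin{equation}\label{def:L}
L=\dive\big((I-XX^T)\na\big)=\dive\big((1-|X|^2)\na\big)+\sum_{i<k}R_{ik}^2,\qquad R_{ik}=X_i\p_k-X_k\p_i.
\end{equation}
It is symmetric on $C^\infty(\Bb)$, with no boundary condition. Let $\cP_n$ be the space of polynomials of degree at most $n$, scalar or vector valued, and let $\cO_n=\cP_n\ominus\cP_{n-1}$. Then $L=-n(n+3)$ on $\cO_n$ \cite{DX}. For integers $\sigma\ge0$ we define, componentwise,
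\[
\Lambda=(1-L)^{1/2},\qquad \|f\|_\sigma=\|\Lambda^\sigma f\|,\qquad \ip{f,g}_\sigma=\ip{\Lambda^\sigma f,\Lambda^\sigma g}.
\]
From \eqref{def:L} we see that $\|R_{ik}f\|\le\|f\|_1\le\|f\|_{H^1}$, and that $\|f\|_\sigma\les\|f\|_{H^\sigma}$ for even $\sigma$. We denote by $f^i$ the projection of $f$ onto the sum of the $\cO_n$ with $2^i\le n+1<2^{i+1}$.

A function on $\Bb$ may be regarded as a function on the sphere $\Ss^4=\{(X,w)\in\Rr^3\times\Rr^2:|X|^2+|w|^2=1\}$ that does not depend on $w$. The surface measure projects to $2\pi\,dX$, and the Laplacian of $\Ss^4$ acts on such functions as $L$. Hence $\|\cdot\|_\sigma$ is, up to a constant, the norm of $H^\sigma(\Ss^4)$. In particular, multiplication by a smooth function is bounded in each of these norms, $[\Lambda^\sigma,a]$ is an operator of order $\sigma-1$ on $\Ss^4$, and
\begin{equation}\label{sob}
\|f\|_{C^q(\Ss^4)}\les\|f\|_{q+3},\qquad \|fg\|_\sigma\les\|f\|_{\lfloor\sigma/2\rfloor+3}\|g\|_\sigma+\|g\|_{\lfloor\sigma/2\rfloor+3}\|f\|_\sigma.
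\end{equation}
It follows that, for some $c>0$,
\begin{equation}\label{garding}
\ip{af,f}_\sigma\ge c\|f\|_\sigma^2-C\|f\|_{\sigma-1}\|f\|_\sigma,
\end{equation}
where the last term is absent when $\sigma=0$.

\begin{lemm}\label{lemm:grad}
We have $\|\na f\|_\sigma\les\|f\|_{\sigma+2}$. Hence $\|f\|_{H^k}\les\|f\|_{2k}$, and $f\in C^\infty(\Bb)$ if and only if all its norms $\|f\|_\sigma$ are finite.
\end{lemm}
\begin{proof}
The rotations $\Theta_i=X_i\p_{w_1}-w_1\p_{X_i}$ are tangent to $\Ss^4$, and
\[
\Theta_kf=-w_1\p_kf,\qquad \Theta_i\Theta_kf=-X_i\p_kf+w_1^2\p_i\p_kf.
\]
Evaluate the first identity at a point where $w_2=0$ and the second at a point where $w_1=0$. By invariance under rotations of $w$, both $|w||\na f|$ and $|X||\na f|$ are bounded pointwise by the first two derivatives of $f$ on $\Ss^4$. This proves the case $\sigma=0$.

For $\sigma>0$, since $\na$ does not raise the degree,
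\[
2^{i\sigma}\|(\na f)^i\|\le2^{i\sigma}\sum_{k\ge i}\|\na f^k\|\les\sum_{k\ge i}2^{(i-k)\sigma}\,2^{k(\sigma+2)}\|f^k\|.
\]
Young's inequality for sequences concludes the proof.
\end{proof}

\subsection{Commutators with the projectors}

\begin{lemm}\label{lemm:commute}
The operators $\PP,\QQ,\cC,\cC^*$ commute with $\Lambda$. Moreover, $\|SG\|_{\sigma+1}\les\|G\|_\sigma$ and $\|S^*J\|_{\sigma+1}\les\|J\|_\sigma$.
\end{lemm}
\begin{proof}
The Leray projector of the ball preserves each $\cP_n$ \cite{BR,CdVV}. So does $\QQ$, because $q\mapsto\Delta((1-|X|^2)q)$ is injective, hence bijective, on $\cP_{n-1}$. Being self-adjoint, both projectors preserve each $\cO_n$. This proves the first assertion.

A divergence-free field $F\in\cP_n$ is the curl of $F_1=\int_0^1\tau F(\tau X)\times X\,d\tau\in\cP_{n+1}$. Thus $S^*F=\PP F_1\in\cP_{n+1}$. If in addition $F\in V$, the tangential part of $F_1$ on the unit sphere is closed, so it is the tangential gradient of a function $\phi$. On the sphere, $X\times\na\phi=X\times F_1$ is a polynomial of degree at most $n+2$. Rotations preserve each space of spherical harmonics, so we may take $\phi\in\cP_{n+2}$. Then $SF=\QQ(F_1-\na\phi)\in\cP_{n+1}$.

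By duality, $S$ and $S^*$ map $\cO_n$ into $\cO_{n-1}\oplus\cO_n\oplus\cO_{n+1}$. They are bounded from $\|\cdot\|$ to $\|\cdot\|_1$, since $\|\cdot\|_1\le\|\cdot\|_{H^1}$. The estimates for all $\sigma$ follow by almost orthogonality.
\end{proof}

\begin{lemm}\label{lemm:inv}
Let $\Pi$ be an orthogonal projector on $L^2(\Bb)^3$ that commutes with $\Lambda$, and let $h$ be a smooth field in its range. The unique $z$ in the range of $\Pi$ with $\Pi(az)=h$ is smooth, and $\|z\|_\sigma\les\|h\|_\sigma$. In particular, $\cM^{-1}$ is bounded in every norm $\|\cdot\|_\sigma$.
\end{lemm}
\begin{proof}
Let $z_n$ be the Galerkin approximation of $z$ in $\Pi\cP_n$. This space is invariant under $\Lambda$, so we may test with $\Lambda^{2\sigma}z_n$. By \eqref{garding}, $\|z_n\|\les\|h\|$ and $\|z_n\|_\sigma\les\|h\|_\sigma+\|z_n\|_{\sigma-1}$ for $\sigma\ge1$. We argue by induction on $\sigma$ and let $n\to\infty$.
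\end{proof}

\subsection{Proof of Theorem \ref{theo:coer}}

\begin{prop}\label{prop:coer}
For $U\in V\cap\cP_n$ we have $\|U\|\les(n+1)\|\cC U\|$. Consequently, $\|U\|_\sigma\les\|\cC U\|_{\sigma+1}$ for all smooth $U\in V$.
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{hypo}
\|\na\phi\|\les\|\p_3\phi\|_1\qquad\text{if $\phi$ is smooth and vanishes on }\p\Bb.
\end{equation}
Let $i\in\{1,2\}$ and $R=R_{i3}$. Then $\p_i\phi=R\p_3\phi-\p_3R\phi$ and $\p_iR\phi=R\p_i\phi+\p_3\phi$. Both $\phi$ and $R\phi$ vanish on $\p\Bb$, so $\ip{\p_i\phi,\p_3R\phi}=\ip{\p_3\phi,\p_iR\phi}$. As $R$ is antisymmetric, we obtain
\[
\|\p_i\phi\|^2=2\ip{\p_i\phi,R\p_3\phi}-\|\p_3\phi\|^2,
\]
which gives \eqref{hypo}.

Now write $U\times e_3=F+\na\phi$, where $F=\gamma^{-1}\cC U\in\cP_n$ and $\phi$ vanishes on $\p\Bb$. Since $\p_3\phi=-F_3$, inequality \eqref{hypo} yields
\[
\|U_1\|+\|U_2\|\les(n+1)\|F\|.
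\]

To estimate $U_3$, write a polynomial primitive of $U_3$ with respect to $X_3$ as $\psi_0(X',X_3^2)+X_3\psi_1(X',X_3^2)$. Set
\[
\zeta=\psi_1(X',1-|X'|^2),\qquad \psi=\psi_0(X',X_3^2)+X_3\psi_1(X',X_3^2)-\psi_0(X',1-|X'|^2)-X_3\zeta.
\]
Then $\zeta\in\cP_n$ does not depend on $X_3$, and $\psi\in\cP_{n+1}$ vanishes on $\p\Bb$. Hence $U_3=\zeta+\p_3\psi$ is an orthogonal decomposition. Since $\curl F=\curl(U\times e_3)=\p_3U$, we have by \eqref{hypo}
\[
\|\p_3\psi\|^2=-\ip{\curl F,\psi e_3}=-\ip{F,\na\psi\times e_3}\les(n+1)\|F\|\|\p_3\psi\|.
\]
Finally, $U$ is orthogonal to $\na(X_3\zeta)$. The field $X\times\na\zeta$ is divergence-free, and $e_3\times(X\times\na\zeta)=-X_3\na\zeta$. Therefore
\[
\|\zeta\|^2=-\ip{U,X_3\na\zeta}=\ip{U\times e_3,X\times\na\zeta}=\ip{F,X\times\na\zeta}\les(n+1)\|F\|\|\zeta\|.
\]
This proves the first inequality. The second follows because $\cC$ preserves the spaces $\cO_n$.
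\end{proof}

Under the hypotheses of Theorem \ref{theo:coer}, take $\beta=1$ and let $j$ be the divergence-free projection of $u\times e_3$ in $\Omega$. Then $\cC U=\QQ(aJ)$, so $\|U\|\les\|aJ\|_1\les\|j\|_{H^1(\Omega)}$. This proves the theorem. \qed

\subsection{Commutators with transport}

By Lemma \ref{lemm:grad}, a general derivative costs two units in our scale. A field tangent to the boundary costs only one. For even $\sigma\ge2$, smooth $U\in V$ and $v=\rho^{-1}U$, put
\[
\cR_\sigma(U,F)=\|[\Lambda^\sigma,v\cdot\na]F\|+\|v\cdot\na F\|_{\sigma-1}.
\]

\begin{prop}\label{prop:transport}
We have
\begin{align}
\cR_\sigma(U,F)&\les\|U\|_{\sigma+7}\|F\|_\sigma,\label{T0}\\
\cR_\sigma(U,F)&\les\|U\|_7\|F\|_\sigma+\|U\|_\sigma\|F\|_7.\label{T1}
\end{align}
\end{prop}
\begin{proof}
The quantity $\cR_\sigma$ is a seminorm in each argument. By Lemma \ref{lemm:commute}, each $U^i$ is a polynomial field in $V$. Thus $X\cdot U^i=(1-|X|^2)q_i$ for a polynomial $q_i$. Hardy's inequality and Lemma \ref{lemm:grad} give $\|q_i\|\les2^{2i}\|U^i\|$.

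The vector field $Y_i=\rho^{-1}(U^i,-q_iw)$ is tangent to $\Ss^4$, and acts on functions of $X$ as $\rho^{-1}U^i\cdot\na$. By \eqref{sob}, $\|Y_i\|_{C^k(\Ss^4)}\les2^{i(k+5)}\|U^i\|$. Since $\Lambda^\sigma$ is a differential operator on $\Ss^4$, the Leibniz rule gives
\begin{equation}\label{T2}
\cR_\sigma(U^i,F)\les\sum_{k=1}^\sigma2^{i(k+5)}\|U^i\|\|F\|_{\sigma+1-k}.
\end{equation}
Summing over $i$ proves \eqref{T0}.

For \eqref{T1} we use $\cR_\sigma(U,F)\le\sum_i\cR_\sigma(U^i,F^{\ge i})+\sum_i\cR_\sigma(U^{>i},F^i)$. Since $\|F^{\ge i}\|_{\sigma+1-k}\les2^{-i(k-1)}\|F\|_\sigma$, estimate \eqref{T2} bounds the first sum by
\[
C\sum_i2^{6i}\|U^i\|\|F\|_\sigma\les\|U\|_7\|F\|_\sigma.
\]
In the second sum we estimate the two halves of the commutator separately, with $\na F^i$ and its derivatives in $L^\infty$. By \eqref{sob} and Lemma \ref{lemm:grad},
\[
\cR_\sigma(U^{>i},F^i)\les\sum_{k=0}^\sigma\|U^{>i}\|_{\sigma-k}\,2^{i(k+5)}\|F^i\|\les2^{5i}\|F^i\|\|U\|_\sigma.
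\]
The sum over $i$ is bounded by $C\|U\|_\sigma\|F\|_7$.
\end{proof}

\section{Proof of Theorem \ref{theo:IL}}\label{sec:IL}

The next three statements are formulated so that they also apply to the full system. We begin with the energy estimate. Since $v$ is tangent to the boundary and $a$ is symmetric, an integration by parts gives
\begin{equation}\label{ibp}
|\ip{a\,v\cdot\na F,F}|\les\|U\|_{C^1(\Bb)}\|F\|^2\les\|U\|_5\|F\|^2.
\end{equation}

\begin{lemm}\label{lemm:energy}
Let $\sigma\ge2$ be even. Let $U,U'\in V$ and $J'\in W$ be smooth and time dependent, with $v=\rho^{-1}U$ and
\begin{equation}\label{sys}
\cM\p_tU'+\cC^*J'=\PP(f-a\,v\cdot\na U'),\qquad \QQ(aJ')=\cC U'+\QQ g.
\end{equation}
Then $e=\ip{a\Lambda^\sigma U',\Lambda^\sigma U'}$ satisfies, for some $c>0$,
\[
\frac{de}{dt}+c\|J'\|_\sigma^2\les\|U'\|_{\sigma-1}^2+\|g\|_\sigma^2+\big(\|f\|_\sigma+\cR_\sigma(U,U')+\|U\|_5\|U'\|_\sigma\big)\|U'\|_\sigma.
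\]
\end{lemm}
\begin{proof}
Pair the first equation with $\Lambda^{2\sigma}U'\in V$ and the second with $\Lambda^{2\sigma}J'\in W$. By Lemma \ref{lemm:commute} the terms containing $\cC$ cancel, and we find
\begin{equation}\label{ident}
\frac12\frac{de}{dt}+\ip{aJ',J'}_\sigma=-\ip{[\Lambda^\sigma,a]\p_tU',\Lambda^\sigma U'}-\ip{a\,v\cdot\na U',U'}_\sigma+\ip{f,U'}_\sigma+\ip{g,J'}_\sigma.
\end{equation}
Lemma \ref{lemm:inv} gives $\|J'\|_{\sigma-1}\les\|U'\|_{\sigma-1}+\|g\|_{\sigma-1}$. Hence, by \eqref{garding},
\[
\ip{aJ',J'}_\sigma\ge c\|J'\|_\sigma^2-C\big(\|U'\|_{\sigma-1}+\|g\|_\sigma\big)\|J'\|_\sigma.
\]

Next write $\p_tU'=P_1+P_2$, with $P_1=\cM^{-1}(\PP f-\cC^*J')$ and $P_2=-\cM^{-1}\PP(a\,v\cdot\na U')$. As $[\Lambda^\sigma,a]$ has order $\sigma-1$,
\begin{align*}
|\ip{[\Lambda^\sigma,a]P_1,\Lambda^\sigma U'}|&\le\|[\Lambda^\sigma,a]P_1\|_1\|U'\|_{\sigma-1}\les\big(\|J'\|_\sigma+\|f\|_\sigma\big)\|U'\|_{\sigma-1},\\
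|\ip{[\Lambda^\sigma,a]P_2,\Lambda^\sigma U'}|&\les\|P_2\|_{\sigma-1}\|U'\|_\sigma\les\cR_\sigma(U,U')\|U'\|_\sigma.
\end{align*}
For the transport term we use
\[
\Lambda^\sigma(a\,v\cdot\na U')=[\Lambda^\sigma,a](v\cdot\na U')+a[\Lambda^\sigma,v\cdot\na]U'+a\,v\cdot\na\Lambda^\sigma U'.
\]
The first two terms are bounded in $L^2$ by $C\cR_\sigma(U,U')$, and the third is treated by \eqref{ibp}. We insert these bounds into \eqref{ident} and apply Young's inequality.
\end{proof}

The decay will come from the fact that the linearized operator can be inverted with a loss of two derivatives.

\begin{lemm}\label{lemm:stat}
For smooth $f,g\in V$ there exist smooth $U\in V$ and $J\in W$ such that
\[
\cC^*J=-\cM f,\qquad \cC U-\QQ(aJ)=Sg,\qquad \|U\|_\sigma+\|J\|_{\sigma+1}\les\|f\|_{\sigma+2}+\|g\|_\sigma\quad\text{for all }\sigma.
\]
\end{lemm}
\begin{proof}
Let $\Pi$ be the orthogonal projector onto the kernel of $\cC^*$ in $W$. It commutes with $\Lambda$. By Proposition \ref{prop:coer}, $\cC$ is injective from $V\cap\cO_n$ to $W\cap\cO_n$. Let $T$ be its left inverse that vanishes on the orthogonal complement of the range. Then $T$ and $T^*$ have norm $O(n+1)$ on $\cO_n$, and
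\[
\cC^*T^*=I\quad\text{on }V,\qquad \cC T=I-\Pi\quad\text{on }W.
\]
Set $J_0=-T^*\cM f$. By Lemma \ref{lemm:inv} there is $z$ in the range of $\Pi$ with $\Pi(az)=-\Pi(aJ_0+Sg)$. Let $J=J_0+z$. Then $\cC^*J=-\cM f$, and $\|J\|_{\sigma+1}\les\|f\|_{\sigma+2}+\|g\|_\sigma$ by Lemmas \ref{lemm:commute} and \ref{lemm:inv}. The field $\QQ(aJ)+Sg$ is annihilated by $\Pi$, so $U=T(\QQ(aJ)+Sg)$ has the required properties.
\end{proof}

For a function of $(X,t)$ we define, at each time,
\[
|f|_\sigma^2=\sum_{2k\le\sigma}\|\p_t^kf\|_{\sigma-2k}^2.
\]
By the Leibniz rule, the product estimate in \eqref{sob} also holds for these norms.

\begin{prop}\label{prop:boot}
Let $Z$ be smooth on $\Bb\times[0,T^*)$. Let $N_\sigma$ denote either $\|Z\|_\sigma$ for all $\sigma$, or $|Z|_\sigma$ for all $\sigma$. Suppose that for each integer $m\ge14$, with $s=2m+2$ and $K=N_{m+8}$, the following hold with constants independent of $Z$.
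\begin{itemize}
\item[(a)] There are $\kappa>0$ and a smooth function $\cE(t)$ such that, whenever $K\le\kappa$,
\[
N_s^2\les\cE\les N_s^2,\qquad \frac{d\cE}{dt}\le CN_{s-1}^2+CK\cE.
\]
\item[(b)] For all $t<T^*$,
\[
N_0(t)\les\ip{t}^{-m}\Big(N_s(0)+\int_0^{t/2}KN_s\,d\tau\Big)+\int_{t/2}^tN_3^2\,d\tau.
\]
\end{itemize}
Suppose also that $N_{20}$ is unbounded if $T^*<\infty$. If $N_{30}(0)$ is sufficiently small, then $T^*=\infty$ and
\[
N_\sigma(t)\les N_{30}(0)\ip{t}^{\sigma/2-14}\qquad(\sigma\le30).
\]
Moreover, $N_\sigma(t)=O(t^{-\nu})$ for all $\sigma$ and $\nu$.
\end{prop}
\begin{proof}
By (a) with $m=14$, we have $\cE'\le C\cE$ as long as $N_{30}$ is small. Hence $T^*>1$ and $N_{30}\les N_{30}(0)$ on $[0,1]$. For $m\ge14$ and $1\le T<T^*$, set
\[
x=\sup_{t\le T}\ip{t}^mN_0(t),\qquad y=\sup_{t\le T}\ip{t}^{-1}N_s(t).
\]

{\it Step 1: interpolation.} We claim that
\begin{equation}\label{interp}
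N_\sigma(t)\les x^{1-\sigma/s}y^{\sigma/s}\ip{t}^{\sigma/2-m},\qquad \sigma\le s,\quad t\le T.
\end{equation}
For the norms $\|\cdot\|_\sigma$ this is H\"older's inequality, since $s=2(m+1)$. For the norms $|\cdot|_\sigma$, choose a unit interval $I\subset[0,T]$ containing $t$. The Landau--Kolmogorov inequality gives
\[
\|\p_t^kZ(t)\|\les\big(\sup_IN_0\big)^{1-2k/s}\big(\sup_IN_s\big)^{2k/s}.
\]
Interpolating between this bound and $\|\p_t^kZ\|_{s-2k}\le N_s$, we obtain \eqref{interp}.

{\it Step 2: a closed inequality.} Suppose that for some $t_0\in[0,T]$,
\begin{equation}\label{small}
K\le\kappa\quad\text{on }[t_0,T],\qquad \int_{t_0}^T\ip{t}K\,dt\le\delta,
\end{equation}
where $\delta\le1$ is a small constant depending on $m$. By \eqref{interp}, $N_{s-1}^2\les x^{2/s}y^{2-2/s}\ip{t}$. Thus (a) and Gr\"onwall's lemma give $y\les\sup_{[0,t_0]}N_s+x^{1/s}y^{1-1/s}$. By Young's inequality,
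\[
y\les\sup_{[0,t_0]}N_s+x.
\]
On the other hand, (b) gives
\[
x\les N_s(0)+\int_0^{t_0}KN_s\,dt+\delta y+\sup_{t\le T}\ip{t}^{m+1}N_3^2.
\]
The constants do not depend on $t_0$ or $T$. Fixing $\delta$ small, we conclude that
\begin{equation}\label{closed}
x+y\les\sup_{[0,t_0]}N_s+\int_0^{t_0}KN_s\,dt+\sup_{t\le T}\ip{t}^{m+1}N_3^2.
\end{equation}

{\it Step 3: global existence.} Take $m=14$ and $t_0=0$. By \eqref{interp}, $K\les(x+y)\ip{t}^{-3}$ and $N_3^2\les(x+y)^2\ip{t}^{-25}$. So if $x+y$ is below a fixed threshold, then \eqref{small} holds, and \eqref{closed} gives $x+y\les N_{30}(0)+(x+y)^2$. A continuity argument starting from $T=1$ yields $x+y\les N_{30}(0)$ for all $T<T^*$. Hence $T^*=\infty$, and the stated bound is \eqref{interp}.

{\it Step 4: rapid decay.} Let $m\ge15$, and suppose that $x+y$ is bounded uniformly in $T$ at level $m-1$. By \eqref{interp} at that level,
\[
N_{m+8}=O(t^{(10-m)/2})=O(t^{-5/2}),\qquad N_3^2=O(t^{5-2m}).
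\]
So \eqref{small} holds at level $m$ for a large $t_0$ and all $T\ge t_0$, and the right-hand side of \eqref{closed} is bounded uniformly in $T$. By induction this is true for every $m$, and \eqref{interp} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:IL}]
The substitution $u(x,t)=\beta^2\tilde u(x,\beta^2t)$ reduces the problem to $\beta=1$. We apply Proposition \ref{prop:boot} with $Z=U$ and $N_\sigma=\|U\|_\sigma$.

Hypothesis (a) follows from Lemma \ref{lemm:energy} with $\sigma=s$, $U'=U$, $f=-\Gamma(U,U)$ and $g=0$, together with \eqref{sob} and \eqref{T1}.

For (b), write the equation as $\p_tU=\cL_0U+F$, where
\[
\cL_0=-\cM^{-1}\cC^*(\QQ a|_W)^{-1}\cC,\qquad F=-\cM^{-1}\PP\big(a\,v\cdot\na U+\Gamma(U,U)\big).
\]
The operator $\cL_0$ is bounded on $V$, and it is self-adjoint and nonpositive for $\ip{a\cdot,\cdot}$. By the spectral theorem, $\|\cL_0^me^{t\cL_0}\|\les t^{-m}$. Applying Lemma \ref{lemm:stat} $m$ times with $g=0$, we can write any smooth $f\in V$ as $\cL_0^mf_m$ with $\|f_m\|\les\|f\|_{2m}$. Therefore
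\[
\|e^{t\cL_0}f\|\les\ip{t}^{-m}\|f\|_{2m}.
\]
By \eqref{sob} and Lemma \ref{lemm:grad}, $\|F\|_{2m}\les KN_s$ and $\|F\|\les N_3^2$. Duhamel's formula, split at $t/2$, gives (b).

The continuation hypothesis follows from Theorem \ref{theo:lwp} and $\|U\|_{H^{10}}\les\|U\|_{20}$. We conclude using $\|U(0)\|_{30}\les\|u_0\|_{H^{30}(\Omega)}$ and $\|u\|_{H^k(\Omega)}\les\|U\|_{2k}$.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:MHD}

\subsection{Local solutions}\label{sec:lwp}

Here we prove Theorem \ref{theo:lwp} by the usual iteration. In this subsection all spaces and projectors refer to $\Omega$. In \eqref{IL} the magnetic force is a bounded linear operator on each $H^k(\Omega)$, so the classical theory of the Euler equations \cite{Tem} applies.

For \eqref{MHD}, write $b=\curl A$ with $A\in W$ and $A\times n=0$. The system consists of the Euler equations with force $j\times B$, where $j=\curl^2A$, and of
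\begin{equation}\label{eq:A}
\p_tA+\curl^2A=\QQ f,\qquad f=u\times B.
\end{equation}
With this boundary condition, $\curl^2$ is positive and self-adjoint on $W$, and $\|A\|_{H^{k+2}}\les\|\curl^2A\|_{H^k}$. Compatibility means that all the formal derivatives $\p_t^kA(0)$ lie in its domain.

Put $[f]_\ell=\sum_{k\le\ell}\|\p_t^kf\|_{H^{2\ell-2k}(\Omega)}$. By the Leibniz rule and Sobolev embedding,
\begin{equation}\label{tame}
\begin{aligned}
[fg]_\ell&\les[f]_\ell[g]_\ell&&(\ell\ge2),\\
[fg]_{\ell+1}&\les[f]_{\ell-1}[g]_{\ell+1}+[f]_{\ell+1}[g]_{\ell-1}&&(\ell\ge5).
\end{aligned}
\end{equation}
Fix $\ell\ge5$ and $T\le1$. We differentiate \eqref{eq:A} up to $\ell$ times in $t$, apply the energy estimate, and then use elliptic regularity. For a given source $f$ this yields
\begin{equation}\label{loc1}
\sup_{[0,T]}[b]_\ell^2+\int_0^T[j]_\ell^2\,dt\les[b]_\ell^2(0)+\int_0^T[f]_\ell^2\,dt.
\end{equation}
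For the Euler equations with a given force $h$ we have \cite{Tem}
\begin{equation}\label{loc2}
\frac{d}{dt}\|u\|_{H^{2\ell}}\les\|u\|_{W^{1,\infty}}\|u\|_{H^{2\ell}}+\|h\|_{H^{2\ell}}.
\end{equation}
The identity $\p_tu=\PP(h-u\cdot\na u)$ then bounds $[u]_\ell$ in terms of $\|u\|_{H^{2\ell}}$ and $[h]_{\ell-1}$.

We iterate among pairs with the prescribed time derivatives at $t=0$, inserting the previous iterate into $f=u\times B$ and $h=j\times B$. By \eqref{tame}, $[f]_\ell$ and $[h]_{\ell-1}$ are bounded in time, and $[h]_\ell$ is square integrable. Their contributions to \eqref{loc1} and to the integrated form of \eqref{loc2} are therefore $O(T^{1/2})$. So the iterates remain bounded for a time $T$ depending only on the $H^{2\ell}$ norm of the data. For small $T$ they contract in the norm $\|(u,b)\|_{L^\infty_tL^2}+\|j\|_{L^2_tL^2}$. This gives existence and uniqueness.

Finally, suppose that $[(u,b)]_\ell$ is bounded on a time interval. By the second inequality in \eqref{tame}, estimates \eqref{loc1}--\eqref{loc2} at level $\ell+1$ are linear in the norms of that level. Gr\"onwall's lemma then bounds $[(u,b)]_{\ell+1}$. Hence the lifespan is the same for all $\ell\ge5$. The solution is smooth, and it can be continued as long as its $H^{10}$ norm is bounded. \qed

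\subsection{Decay for the linearized system}

We return to the ball. For $Z=(U,G)$ and $Z'=(U',G')$ in the complexification of $V\times V$, let
\[
(Z,Z')=\ip{aU,U'}+\ip{aG,G'}.
\]
Within this subsection we use the associated norm, which is equivalent to the $L^2$ norm. When $G,G'\in H^1$, write $J=\curl(aG)$ and $J'=\curl(aG')$, and set
\[
\mathfrak q(Z,Z')=\ip{aJ,J'}+\ip{J,\cC U'}-\ip{\cC U,J'}.
\]
The div--curl estimate in $\Omega$ gives $\operatorname{Re}\mathfrak q(Z,Z)=\ip{aJ,J}\ge c\|G\|_{H^1}^2$. Thus $\mathfrak q$ is a densely defined, closed, accretive form on $V\times(V\cap H^1)$, and it is sectorial after a shift. Let $-\cL$ be the associated operator. It follows that $\cL$ generates a contraction semigroup.

Suppose that $Z$ is smooth and that $E_0=aJ-\gamma U\times e_3$ has zero tangential trace. An integration by parts shows that $Z$ lies in the domain of $\cL$, with
\begin{equation}\label{formL}
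\cL Z=\big(-\cM^{-1}\cC^*J,\ -\curl E_0\big).
\end{equation}

\begin{lemm}\label{lemm:linear}
For smooth $F\in V\times V$ and every integer $m\ge0$, we have $\|e^{t\cL}F\|\les\ip{t}^{-m}\|F\|_{2m}$.
\end{lemm}
\begin{proof}
Let $\operatorname{Re}z>0$ and $(z-\cL)Z=F$, so that $z(Z,Z')+\mathfrak q(Z,Z')=(F,Z')$. Taking $Z'=Z$ and the real part, we get
\begin{equation}\label{res}
\operatorname{Re}z\,\|Z\|^2+\|J\|^2+\|G\|^2\les\|F\|\|Z\|.
\end{equation}
The imaginary part gives $|\operatorname{Im}z|\|Z\|^2\les\|F\|\|Z\|+\|J\|\|Z\|\les\|F\|\|Z\|+\|Z\|^2$. Hence $|z|\|Z\|\les\|F\|$ for large $|z|$.

For bounded $|z|$, take $Z'=(U,-G)$. Then $\mathfrak q(Z,Z')$ is real, so
\[
|\operatorname{Im}z|\,\big|\ip{aU,U}-\ip{aG,G}\big|\le\|F\|\|Z\|.
\]
Together with \eqref{res}, this again gives $|z|\|Z\|\les\|F\|$. The semigroup is therefore bounded analytic \cite[Theorem II.4.6]{EN}, and $\|\cL^me^{t\cL}\|\les t^{-m}$.

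Now let $F=(f,g)$. Take $U$ and $J$ from Lemma \ref{lemm:stat} and set $G=\cM^{-1}S^*J$. Then $\curl(aG)=J$ and $\QQ E_0=-Sg$. So $E_0+Sg$ is the gradient of a function vanishing on the boundary. Consequently $E_0$ has zero tangential trace and $-\curl E_0=g$. By \eqref{formL}, $Z=(U,G)$ is a smooth solution of $\cL Z=F$, and $\|Z\|_\sigma\les\|F\|_{\sigma+2}$.

Repeating this $m$ times, we obtain $F=\cL^mF_m$ with $\|F_m\|\les\|F\|_{2m}$. This proves the lemma for $t\ge1$. For $t\le1$ it follows from the contraction property.
\end{proof}

\subsection{Estimates for mixed derivatives}

Let $Z=(U,G)$ be a smooth solution of \eqref{eq:U}--\eqref{eq:Amp}. Fix $m\ge14$ and put
\[
\ell=m+1,\qquad s=2\ell,\qquad K=|Z|_{\ell+7}.
\]
We assume that $K\le1$. For $0\le k\le\ell$, we write $U_k,G_k,J_k$ for the $k$th time derivatives in this subsection. They satisfy
\begin{equation}\label{sysk}
\cM\p_tU_k+\cC^*J_k=\PP(f_k-a\,v\cdot\na U_k),\qquad \QQ(aJ_k)=\cC U_k+\QQ g_k-SG_{k+1},
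\end{equation}
where
\[
f_k=-a[\p_t^k,v\cdot\na]U+\p_t^k\big(\rho^{-1}J\times G-\Gamma(U,U)\big),\qquad g_k=\p_t^k(\rho^{-1}U\times G).
\]
Since $\cM G_k=S^*J_k$, Lemmas \ref{lemm:commute} and \ref{lemm:inv} give
\begin{equation}\label{gain}
\|SG_k\|_{\sigma+2}\les\|G_k\|_{\sigma+1}\les\|J_k\|_\sigma.
\end{equation}

\begin{lemm}\label{lemm:nonlin}
Let $\sigma=s-2k$. Then
\[
\|f_k\|_\sigma\les K\big(|Z|_s+|J|_s\big),\qquad \|g_k\|_\sigma\les K|Z|_s.
\]
If $k<\ell$, then also $\cR_\sigma(U,U_k)\les K|Z|_s$.
\end{lemm}
\begin{proof}
The terms $U\times G$, $\Gamma(U,U)$ and $J\times G$ are covered by the product estimate, since $|J|_{\ell+3}\les|G|_{\ell+5}\le K$ by Lemma \ref{lemm:grad}.

The commutator $[\p_t^k,v\cdot\na]U$ is a sum of products of a time derivative of $\p_tv$ and a time derivative of $\na U$, of total order $k-1$. Its norm $\|\cdot\|_\sigma$ is therefore bounded by
\[
C|\p_tv|_{\ell+2}|\na U|_{s-2}+C|\na U|_{\ell+2}|\p_tv|_{s-2}\les K|Z|_s.
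\]

For $\cR_\sigma$, we use \eqref{T0} if $\sigma\le\ell$. If $\sigma>\ell$, then $2k<\ell$ and $\|U_k\|_7\le K$, so we can use \eqref{T1}.
\end{proof}

Define
\[
e_k=\ip{a\Lambda^{s-2k}U_k,\Lambda^{s-2k}U_k}\quad(0\le k<\ell),\qquad e_\ell=\ip{aU_\ell,U_\ell}+\ip{aG_\ell,G_\ell}.
\]

\begin{lemm}\label{lemm:hier}
For $0\le k<\ell$ and $\sigma=s-2k$,
\begin{equation}\label{hier1}
\frac{de_k}{dt}+c\|J_k\|_\sigma^2\les\|J_{k+1}\|_{\sigma-2}^2+\|U_k\|_{\sigma-1}^2+K\big(|Z|_s^2+|J|_s^2\big).
\end{equation}
Moreover,
\begin{equation}\label{hier2}
\frac{de_\ell}{dt}+c\|J_\ell\|^2\les K\big(|Z|_s^2+|J|_s^2\big).
\end{equation}
\end{lemm}
\begin{proof}
For \eqref{hier1}, apply Lemma \ref{lemm:energy} to \eqref{sysk} with $g=g_k-SG_{k+1}$. By \eqref{gain}, $\|SG_{k+1}\|_\sigma\les\|J_{k+1}\|_{\sigma-2}$. The other terms are bounded by Lemma \ref{lemm:nonlin}.

For \eqref{hier2}, take $k=\ell$ in \eqref{sysk} and pair the two equations with $U_\ell$ and $J_\ell$. The terms containing $\cC$ cancel, and
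\[
\ip{SG_{\ell+1},J_\ell}=\ip{G_{\ell+1},\cM G_\ell}=\frac12\frac{d}{dt}\ip{aG_\ell,G_\ell}.
\]
Hence
\[
\frac12\frac{de_\ell}{dt}+\ip{aJ_\ell,J_\ell}=\ip{f_\ell-a\,v\cdot\na U_\ell,U_\ell}+\ip{g_\ell,J_\ell}.
\]
We conclude by \eqref{ibp} and Lemma \ref{lemm:nonlin}.
\end{proof}

The system \eqref{hier1}--\eqref{hier2} is triangular: the first term on the right of \eqref{hier1} is controlled by the dissipation at the next level. We choose weights $1=c_0\ll c_1\ll\dots\ll c_\ell$ successively and set $\cE=\sum_kc_ke_k$.

\begin{prop}\label{prop:E}
If $K$ is sufficiently small, then
\[
|Z|_s^2\les\cE\les|Z|_s^2,\qquad \frac{d\cE}{dt}\le C|Z|_{s-1}^2+CK\cE.
\]
\end{prop}
\begin{proof}
Clearly $\cE$ is comparable to $|U|_s^2+\|G_\ell\|^2$. Let $k<\ell$ and $\sigma=s-2k$. By \eqref{gain}, the second equation of \eqref{sysk}, and Lemmas \ref{lemm:inv} and \ref{lemm:nonlin},
\[
\|G_k\|_\sigma\les\|J_k\|_{\sigma-1}\les\|U_k\|_{\sigma-1}+\|G_{k+1}\|_{\sigma-2}+K|Z|_s.
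\]
Descending induction on $k$ gives $|G|_s\les\cE^{1/2}+K|Z|_s$. This proves the equivalence when $K$ is small.

Summing the inequalities of Lemma \ref{lemm:hier} with the weights $c_k$, we obtain
\[
\frac{d\cE}{dt}+c|J|_s^2\les|U|_{s-1}^2+K\big(|Z|_s^2+|J|_s^2\big).
\]
For small $K$, the last term in $J$ is absorbed by the left-hand side.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}

Let $(u,B)$ be the maximal solution given by Theorem \ref{theo:lwp}. We apply Proposition \ref{prop:boot} with $Z=(U,G)$ and $N_\sigma=|Z|_\sigma$. Hypothesis (a) is Proposition \ref{prop:E}. The continuation hypothesis follows from $\|Z\|_{H^{10}}\les|Z|_{20}$.

To check (b), note that $U$ and $G$ are both tangent to the boundary, so $U\times G$ is normal to it. Since $E^\flat\times n=0$, the linear part $E_0$ of $E^\flat$ has zero tangential trace. For the same reason, $\curl(\rho^{-1}U\times G)\in V$. Thus $Z(t)$ lies in the domain of $\cL$, and $\p_tZ=\cL Z+F$ with
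\[
F=\Big(\cM^{-1}\PP\big(-a\,v\cdot\na U-\Gamma(U,U)+\rho^{-1}J\times G\big),\ \curl(\rho^{-1}U\times G)\Big)\in V\times V.
\]
By \eqref{sob} and Lemmas \ref{lemm:grad} and \ref{lemm:inv},
\[
\|F\|_{2m}\les\|Z\|_{m+5}\|Z\|_{2m+2}\le KN_s,\qquad \|F\|\les\|Z\|_3^2\le N_3^2.
\]
In Duhamel's formula we use Lemma \ref{lemm:linear} on $[0,t/2]$ and the contraction property on $[t/2,t]$. This gives (b).

It remains to bound the initial value. In $\Omega$ we have
\[
\p_tu=\PP(j\times B-u\cdot\na u),\qquad \p_tb=\Delta b+\curl(u\times B),
\]
with $\PP$ the Leray projector of $\Omega$. Each time derivative costs at most two space derivatives. By induction, for $\eps_0\le1$,
\[
\|\p_t^k(u,b)(0)\|_{H^{30-2k}(\Omega)}\les\eps_0,\qquad k\le15.
\]
Hence $N_{30}(0)\les\eps_0$. If $\eps_0$ is small, Proposition \ref{prop:boot} shows that the solution is global. Since $\|(u,b)\|_{H^k(\Omega)}\les N_{2k}$, it also gives \eqref{decay} and the rapid decay of every Sobolev norm. \qed

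\begin{thebibliography}{99}

\bibitem{ABDG} C.~Amrouche, C.~Bernardi, M.~Dauge and V.~Girault. Vector potentials in three-dimensional non-smooth domains. \emph{Math. Methods Appl. Sci.} 21 (1998), 823--864.

\bibitem{BR} G.~Backus and M.~Rieutord. Completeness of inertial modes of an incompressible inviscid fluid in a corotating ellipsoid. \emph{Phys. Rev. E} 95 (2017), 053116.

\bibitem{BSS} C.~Bardos, C.~Sulem and P.-L.~Sulem. Longtime dynamics of a conductive fluid in the presence of a strong magnetic field. \emph{Trans. Amer. Math. Soc.} 305 (1988), 175--191.

\bibitem{CCL} \'A.~Castro, D.~C\'ordoba and D.~Lear. Global existence of quasi-stratified solutions for the confined IPM equation. \emph{Arch. Ration. Mech. Anal.} 232 (2019), 437--471.

\bibitem{CH} J.~Chen and T.~Y.~Hou. Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis. arXiv:2210.07191.

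\bibitem{CZZ} W.~Chen, Z.~Zhang and J.~Zhou. Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain. \emph{Sci. China Math.} 65 (2022), 309--318.

\bibitem{CdVV} Y.~Colin de Verdi\`ere and J.~Vidal. The spectrum of the Poincar\'e operator in an ellipsoid. arXiv:2305.01369.

\bibitem{Dav} P.~A.~Davidson. Magnetic damping of jets and vortices. \emph{J. Fluid Mech.} 299 (1995), 153--186.

\bibitem{DX} C.~F.~Dunkl and Y.~Xu. \emph{Orthogonal Polynomials of Several Variables}. Second edition, Cambridge University Press, 2014.

\bibitem{Elg} T.~M.~Elgindi. On the asymptotic stability of stationary solutions of the inviscid incompressible porous medium equation. \emph{Arch. Ration. Mech. Anal.} 225 (2017), 573--599.

\bibitem{EN} K.-J.~Engel and R.~Nagel. \emph{One-Parameter Semigroups for Linear Evolution Equations}. Springer, 2000.

\bibitem{GT} Y.~Guo and I.~Tice. Almost exponential decay of periodic viscous surface waves without surface tension. \emph{Arch. Ration. Mech. Anal.} 207 (2013), 459--531.

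\bibitem{Mof} H.~K.~Moffatt. On the suppression of turbulence by a uniform magnetic field. \emph{J. Fluid Mech.} 28 (1967), 571--592.

\bibitem{NN} H.~Q.~Nguyen and T.~T.~Nguyen. On global stability of optimal rearrangement maps. \emph{Arch. Ration. Mech. Anal.} 238 (2020), 671--704.

\bibitem{Park} J.~Park. Stability analysis of the incompressible porous media equation and the Stokes transport system via energy structure. arXiv:2403.14187.

\bibitem{Tem} R.~Temam. On the Euler equations of incompressible perfect fluids. \emph{J. Funct. Anal.} 20 (1975), 32--43.

\bibitem{WX} Y.~Wang and Z.~Xin. Global well-posedness of free interface problems for the incompressible inviscid resistive MHD. \emph{Comm. Math. Phys.} 388 (2021), 1323--1401.

\bibitem{XJL} Y.~Xie, Q.~Jiu and J.~Liu. Sharp decay estimates and asymptotic stability for incompressible MHD equations without viscosity or magnetic diffusion. \emph{Calc. Var. Partial Differential Equations} 63 (2024), 191.

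\bibitem{ZZ} Y.~Zhou and Y.~Zhu. Global classical solutions of 2D MHD system with only magnetic diffusion on periodic domain. \emph{J. Math. Phys.} 59 (2018), 081505.

\end{thebibliography}

\end{document}
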